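\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\T}{\mc{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Hit}{{\rm Hit}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\gin}[1]{g^{\rm in}_{#1}}
\newcommand{\gout}[1]{g^{\rm out}_{#1}}
\newcommand{\rprod}{\mathop{\overrightarrow{\prod}}}
\newcommand{\lprod}{\mathop{\overleftarrow{\prod}}}

\begin{document}

\title[Strict convexity of length functions]{Strict convexity of length functions in higher Teichm\"uller and anti de Sitter geometry}
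\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the length of any geodesic current, measured by any dominant weight, is convex in shear coordinates on the Hitchin component of any split real simple Lie group. We compute the kernel of its Hessian: Convexity is strict exactly when the current crosses every leaf of the lamination. As an application, every Hitchin representation that is not self-dual dominates a self-dual one by a uniform factor. In rank one, we find the optimal form of an inequality of Mazzoli and Viaggi for anti de Sitter 3-manifolds, and the optimal bound for the second variation of length along earthquakes.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Sigma$ be a closed oriented surface of genus at least $2$, with fundamental group $\Gamma$ and Teichm\"uller space $\T$. Convexity is among the most useful features of geodesic length functions on $\T$. For instance, Kerckhoff's solution of the Nielsen realization problem \cite{K83} rests on their convexity along earthquakes.

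Earthquakes are straight lines in the \emph{shear coordinates} that Thurston and Bonahon \cite{Bo96} attach to a maximal geodesic lamination $\lambda$, and convexity persists along all straight lines. This is due to Bestvina, Bromberg, Fujiwara, and Souto \cite{BBFS13} and to Th\'eret \cite{The14}. Mazzoli and Viaggi \cite{MV22} found a proof through anti de Sitter geometry. Their Theorem 3 says that the length of a closed curve or of a measured lamination is convex, and strictly so if it crosses every leaf of $\lambda$. Their Theorem 4 bounds its second variation along earthquakes from below, in the case of a closed curve.

This article answers two questions suggested by these results:
\begin{itemize}
\item In which directions is convexity strict, for an arbitrary geodesic current and on an arbitrary Hitchin component?
\item What is the best bound for the second variation?
\end{itemize}

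\subsection{Hitchin components}
Let $G$ be the group of real points of a split simple algebraic group of adjoint type, such as $\PGL_n(\mb{R})$. Denote by $\fa$ a Cartan subspace, with simple roots $\alpha_i$ and coroots $\alpha_i^\vee$. The \emph{Hitchin component} $\Hit$ consists of the conjugacy classes of those representations $\Gamma\to G$ that can be deformed to a Fuchsian representation in a principal ${\rm PSL}_2(\mb{R})$. It is a real analytic manifold diffeomorphic to a ball \cite{Hit92}, and it equals $\T$ when $G=\PGL_2(\mb{R})$.

The Jordan projection $L_\gamma(\rho)\in\fa$ of $\rho(\gamma)$ extends to an analytic function $L_\mu:\Hit\to\fa$ for every oriented geodesic current $\mu$. Each $\varphi\in\fa^*$ then gives a \emph{length function} $L^\varphi_\mu:=\varphi\circ L_\mu$. We call $\varphi$ \emph{dominant} if $\varphi(\alpha_i^\vee)\ge0$ for all $i$. Hyperbolic length, Hilbert length, and the logarithm of the spectral radius all come from dominant functionals.

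\subsection*{Laminations and shear coordinates}
We view a maximal lamination $\lambda$ in the universal cover $\mb{H}^2$. Its \emph{plaques} are the open ideal triangles of $\mb{H}^2-\lambda$. A Hitchin representation assigns a triangle invariant $\tau(P)$ to each plaque, and a shear $\sigma(P,Q)\in\fa$ to each pair of distinct plaques.

\begin{mainthm}\label{thm:coordinates}
For every $G$ and every maximal lamination $\lambda$, the map $\Phi:\rho\mapsto(\tau,\sigma)$ is a real analytic diffeomorphism from $\Hit$ onto an open convex subset $\mc{C}_\lambda$ of a finite dimensional affine space.
\end{mainthm}

The map depends on the choice of a \emph{positive chart} for triples of flags (Definition \ref{def:chart}), and our results hold for all choices. For $\PGL_n(\mb{R})$ and the chart given by triple ratios, Theorem \ref{thm:coordinates} is due to Bonahon and Dreyer \cite{BD17} (see \cite{MMMZ23} for analyticity). They point out that their construction should extend to split groups, and we follow their definition of the shear. Related deformations of general Anosov representations are studied by Pfeil \cite{Pfe22}.

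\subsection*{Length functions}
Given a current $\mu$, let $\mc{N}_\mu$ be the space of tangent vectors $(\dot\tau,\dot\sigma)$ to $\mc{C}_\lambda$ such that
\[
\dot\tau(P)=\dot\tau(Q)=0\quad\text{and}\quad\dot\sigma(P,Q)=0
\]
whenever some geodesic in the support of $\mu$ meets two distinct plaques $P,Q$. Our main result is the following.

\begin{mainthm}\label{thm:convex}
Let $\lambda$ be a maximal lamination, $\mu$ a geodesic current, and $\varphi\neq0$ a dominant functional. Then:
\begin{enumerate}[(a)]
\item The function $L_\mu^\varphi$ is convex on $\mc{C}_\lambda$.
\item At every point the kernel of its Hessian is $\mc{N}_\mu$, and the function is affine along every segment parallel to $\mc{N}_\mu$.
\item The Hessian is positive definite if and only if every leaf of $\lambda$ is crossed transversely by a geodesic in the support of $\mu$. Otherwise $L^\varphi_\mu$ is not strictly convex.
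\end{enumerate}
Dominance is necessary: If $\psi\in\fa^*$ is not dominant and $\lambda$ has a non-separating closed leaf, then $L^\psi_\gamma$ fails to be convex for some simple closed curve $\gamma$.
\end{mainthm}

For $\PGL_2(\mb{R})$, this extends \cite[Theorem 3]{MV22} and Gendulphe's positivity of the Hessian \cite{Gen15} from curves and measured laminations to all currents, and it describes all degenerate directions.

In higher rank, the closest result is Gupta's theorem \cite{Gup26} that lengths of closed curves are convex when $G=\PGL_n(\mb{R})$. For that group, part (a) follows from his work by density, but strictness is not obtained there. Bridgeman and Labourie \cite{BL23} prove convexity, with a criterion for strictness, along the Hamiltonian flows of lengths of measured laminations. To our knowledge, parts (b) and (c) are new in every rank greater than one, and part (a) is new outside type $A$.

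\subsection*{Domination}
An automorphism $\vartheta$ of the Dynkin diagram acts on $G$, $\fa$, and $\Hit$. For $\PGL_n(\mb{R})$ the non-trivial one sends a representation to its contragredient, and its fixed points are the symplectic or orthogonal Hitchin representations. The other cases correspond to the inclusions $B_{n-1}\subset D_n$, $F_4\subset E_6$, and $G_2\subset D_4$.

\begin{mainthm}\label{thm:domination}
Suppose that $\rho\in\Hit$ is not fixed by $\vartheta$. There exist $j\in\Hit$ fixed by $\vartheta$ and $c<1$ such that
\[
L^\varphi_\gamma(j)\le c\,L^\varphi_\gamma(\rho)
\]
for all $\gamma\in\Gamma$ and all $\vartheta$-invariant dominant $\varphi$. The same inequality holds for translation lengths in the symmetric space of $G$.
\end{mainthm}

Tholozan \cite{Tho17} proved uniform domination of Hilbert lengths for $\PGL_3(\mb{R})$. Gupta \cite{Gup26} obtained domination with $c=1$ for $\PGL_n(\mb{R})$, as conjectured in \cite{LZ17,Tho17}, and asked when it is strict. The passage to $c<1$ uses strict convexity for all currents, and not only for curves.

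\subsection*{Anti de Sitter manifolds and earthquakes}
Write $\ell_X(\gamma)$ for the length of $\gamma$ in $X\in\T$. In the Mess manifold with parameters $X,Y\in\T$, the curve $\gamma$ has length and torsion
\[
\ell_{X,Y}(\gamma)=\frac{\ell_X(\gamma)+\ell_Y(\gamma)}{2},\qquad\theta_{X,Y}(\gamma)=\frac{|\ell_X(\gamma)-\ell_Y(\gamma)|}{2}.
\]
Let $Z\in\T$ and $\nu$ be the induced metric and the bending lamination of a boundary component of its convex core.

\begin{mainthm}\label{thm:ads}
Let $\kappa>0$. The inequality
\[
\cosh(\kappa\,\ell_Z(\gamma))+\cosh(\kappa\,i(\nu,\gamma))\le\cosh(\kappa\,\ell_{X,Y}(\gamma))+\cosh(\kappa\,\theta_{X,Y}(\gamma))
\]
holds for all $X,Y\in\T$ and $\gamma\in\Gamma-\{1\}$ if and only if $\kappa\ge1/2$.
\end{mainthm}

The case $\kappa=1$ is the inequality from which Mazzoli and Viaggi derive their second variation bound. The case $\kappa=1/2$ gives the optimal bound.

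\begin{mainthm}\label{thm:earthquakes}
Let $\ell(t)$ be the length of $\gamma\in\Gamma-\{1\}$ along an earthquake path of a measured lamination $\nu$. Then
\[
\ddot\ell\ge\frac{i(\nu,\gamma)^2-\dot\ell^2}{2\sinh(\ell/2)}.
\]
For any prescribed values $\ell>0$ and $|\dot\ell|<i(\nu,\gamma)$, the right hand side is the infimum of $\ddot\ell$ over all hyperbolic structures, curves, and measured laminations on $\Sigma$ that realize these values.
\end{mainthm}

The bound of \cite[Theorem 4]{MV22} is $|\dot\ell|(i(\nu,\gamma)-|\dot\ell|)/\sinh\ell$. Ours is larger by a factor of at least $2\cosh(\ell/2)$, and it stays positive at the minimum of $\ell$ when $i(\nu,\gamma)>0$.

\subsection*{Ideas of the proofs}
\subsubsection*{Theorems \ref{thm:coordinates} and \ref{thm:convex}}
In Lusztig's canonical bases, the holonomy across $\lambda$ has entries that are sums of exponentials of affine functions of $(\tau,\sigma)$. This gives convexity of $\mc{C}_\lambda$. By Kingman's argument \cite{Kin61} it also gives convexity of lengths, as in \cite{BG26,Gup26}. The new point is a rigidity statement: If a single entry of a long enough block of the holonomy is log-affine, then the deformation is trivial on the middle of the block. So every passage through a deformed block adds a definite amount of convexity. We count these passages along curves approximating $\mu$, as \cite{MV22} does for measured laminations.

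\subsubsection*{Theorems \ref{thm:ads} and \ref{thm:earthquakes}}
Along an earthquake, the two extreme exponentials in the trace of $\gamma$ are explicit and the remainder is log-convex. The Cauchy--Schwarz inequality does the rest.

\subsection*{Structure of the article}
\begin{itemize}
\item Section \ref{sec:positivity} collects the facts we need on positivity and on Hitchin representations.
\item Section \ref{sec:shear} constructs the coordinates and proves Theorem \ref{thm:coordinates}.
\item Section \ref{sec:length} contains the proofs of Theorems \ref{thm:convex} and \ref{thm:domination}.
\item Section \ref{sec:ads} treats rank one and proves Theorems \ref{thm:ads} and \ref{thm:earthquakes}.
\end{itemize}

\section{Positivity and Hitchin representations}\label{sec:positivity}

The aim of this section is to find coordinates on triples of flags in which all ways of crossing a triangle are described by positive matrices.

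\subsection{Positive triples}
Fix Chevalley generators $E_i^\pm$, $1\le i\le r$, and let $U^\pm$ be the corresponding maximal unipotent subgroups. Let $T$ be the Cartan subgroup and $A=\exp\fa$ its identity component. In the flag variety $\mc{F}=G/TU^+$, denote by $F^\pm$ the flag fixed by $U^\pm$. There are commuting involutions $\epsilon\in T$ and $\varpi\in G$ with
\[
\Ad(\epsilon)E_i^\pm=-E_i^\pm,\qquad\Ad(\varpi)E_i^\pm=E_{i^*}^\mp,
\]
where $i\mapsto i^*$ is the opposition involution. Set
\[
w:=\epsilon\varpi,\qquad g^\dagger:=wg^{-1}w.
\]
The anti-automorphism $\dagger$ preserves $A$, so it acts on $\fa$.

We use the following from \cite{Lus94}. For a reduced word $(i_1,\dots,i_N)$ of the longest element of the Weyl group, the map
\[
s\in\mb{R}^N\mapsto u(s)=\exp(e^{s_1}E^+_{i_1})\cdots\exp(e^{s_N}E^+_{i_N})
\]
is an analytic diffeomorphism onto an open set $U^+_{>0}\subset U^+$ that does not depend on the word. We have $U^-_{>0}:=\varpi U^+_{>0}\varpi=(U^+_{>0})^\dagger$, and
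\[
\mc{F}_{>0}:=U^+_{>0}F^-=U^-_{>0}F^+.
\]
Conjugation by $A$ acts freely on $U^+_{>0}$, by translations of $s$. Applying the Bruhat decomposition of ${\rm SL}_2$ to each factor, we find
\begin{equation}\label{eq:bruhat}
u(s)\in U^-e^{\beta}wU^-,
\end{equation}
where $\beta=\beta(u(s))\in\fa$ is linear in $s$.

\begin{dfn}[Frame]
A triple of flags is \emph{positive} if it has the form $g\cdot(F^+,F^-,F)$ with $g\in G$ and $F\in\mc{F}_{>0}$. Such a $g$ is a \emph{frame} of the triple. The frames of a triple form a coset $gA$.
\end{dfn}

\subsection{Canonical bases}
If $G$ is simply laced put $G':=G$. Otherwise, realize $G$ as the fixed subgroup of a diagram automorphism of a simply laced adjoint group $G'$, so that each $E_i^\pm$ is a sum of commuting Chevalley generators of $G'$. The elements $\epsilon,\varpi$ are the same for the two groups, and $U^\pm_{>0}$ is contained in its analogue for $G'$.

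\begin{thm}[Lusztig {\cite[14.4.3, 14.4.11, 14.4.13, 21.1.2]{Lus93}}]\label{thm:lusztig}
The enveloping algebra of the lower unipotent subalgebra of $G'$ has a basis $\mathbf{B}$ of weight vectors, containing the generators, with the following properties:
\begin{enumerate}
\item Its structure constants are non-negative, and it is permuted by the anti-automorphism that fixes the generators.
\item If $V$ is an irreducible $G'$-module with highest weight vector $v^+$, then $b\mapsto bv^+$ is a bijection from $\{b\in\mathbf{B}\mid bv^+\neq0\}$ to a basis of $V$. Up to a global sign, $\varpi$ permutes this basis. Each $b$ satisfies $bv^+\neq0$ for some $V$.
\end{enumerate}
\end{thm}

\begin{dfn}[Positive Module]
A \emph{positive module} is a non-trivial irreducible real $G'$-module $V$ with this basis, regarded as a $G$-module. We write $v^\pm$ for its highest and lowest basis vectors, and $\omega_V\in\fa^*$ for the weight of $v^+$.
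\end{dfn}

The logarithm of the spectral radius of $\rho(\gamma)$ on $V$ is $L^{\omega_V}_\gamma(\rho)$. Every fundamental weight of $G$ has a positive multiple of the form $\omega_V$.

By Theorem \ref{thm:lusztig}, the elements of $\mathbf{B}$ and all the $E_i^\pm$ act on $V$ by non-negative matrices. Moreover:
\begin{equation}\label{eq:strict}
\text{If $u^\pm\in U^\pm_{>0}$, then $u^-u^+$ and $u^+u^-$ have positive entries.}
\end{equation}
Indeed, work in $G'$. The entries in the column $v^+$ of $u^-$ and in the row $v^+$ of $u^+$ are polynomials with non-negative coefficients in the parameters $e^{s_k}$. They are non-zero by irreducibility. This handles $u^-u^+$, and the same argument with $v^-$ handles $u^+u^-$.

\subsection{Positive charts}
\begin{dfn}[Exponential Sum]
An \emph{exponential sum} on a convex set is a convergent sum, finite or countable, of exponentials of affine functions. The empty sum is allowed.
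\end{dfn}

\begin{dfn}[Positive Chart]\label{def:chart}
A \emph{positive chart} consists of an analytic diffeomorphism $\tau$ from the space of $G$-orbits of positive triples $(F_1,F_2,F_3)$ to $\mb{R}^{N-r}$, and of an analytic equivariant choice of frames $g_j$ of $(F_j,F_{j+1},F_{j+2})$, $j\in\mb{Z}/3$. We require that the six \emph{corner matrices}
\[
m_{jk}:=g_j^{-1}g_kw\qquad(j\ne k)
\]
have the form $ue^h$, where:
\begin{itemize}
\item $h\in\fa$ is an affine function of $\tau$.
\item $u\in U^+_{>0}$ if $k=j-1$, and $u\in U^-_{>0}$ if $k=j+1$.
\item In every positive module, the entries of $u$ are finite exponential sums in $\tau$.
\end{itemize}
\end{dfn}

Note that $m_{kj}=m_{jk}^\dagger$. For $\PGL_n(\mb{R})$, take the logarithms of the triple ratios, and the frames in which the line of the third flag is spanned by $(1,\dots,1)$. The corner matrices are then products of matrices $\exp(E_i^\pm)$ and of diagonal matrices that are monomial in the triple ratios \cite[\S9]{FG06}. So this is a positive chart.

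For general $G$, Ishibashi and Oya \cite{IO20} prove Laurent positivity of such matrices in Goncharov--Shen coordinates. We give a short proof of the form that we need.

\begin{pro}\label{pro:chart}
Every $G$ has a positive chart.
\end{pro}

\begin{proof}
Call a family in $U^\pm_{>0}$ \emph{good} if its entries in every positive module are finite exponential sums of the parameter.

\begin{claim}\label{cl:good}
A family $u$ in $U^\pm_{>0}$ is good as soon as the coordinates of $uv^\mp$ are finite exponential sums in every positive module. If $u$ is good, then so is $u^\dagger$.
\end{claim}

\begin{proof}[Proof of the claim]
Conjugation by $\varpi$ permutes matrix entries and commutes with $\dagger$, so we may take $u\in U^-_{>0}$. Expand it as a formal series $\sum_{b\in\mathbf{B}}c_b(u)b$. Each $c_b(u)$ is a coordinate of $uv^+$ in some module, and each $b$ acts by non-negative matrices. This proves the first assertion, and shows that $u$ is good exactly when all the $c_b(u)$ are finite exponential sums. Finally $u^\dagger=\varpi(\epsilon u^{-1}\epsilon)\varpi$, and $u\mapsto\epsilon u^{-1}\epsilon$ permutes the coefficients $c_b$ by Theorem \ref{thm:lusztig}(1).
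\end{proof}

For $u\in U^+_{>0}$, define $u'\in U^+_{>0}$ by $u'F^-=u^\dagger F^+$.

\begin{claim}\label{cl:twist}
If $u$ is good and $\beta(u)$ is affine, then the same holds for $u'$.
\end{claim}

\begin{proof}[Proof of the claim]
Write $u=y_1e^\beta wy_2$ with $y_1,y_2\in U^-$. Then $u^\dagger=y_2^\dagger we^{\beta^\dagger}y_1^\dagger$ with $y_1^\dagger,y_2^\dagger\in U^+$. Hence $u'=y_2^\dagger$ and
\[
u'v^-=\pm e^{-\omega_V(\beta^\dagger)}u^\dagger v^+.
\]
The sign is $+$ because $u'v^-$ and $u^\dagger v^+$ have non-negative coordinates. By Claim \ref{cl:good}, $u'$ is good. Also $u'=u^\dagger(y_1^\dagger)^{-1}e^{-\beta^\dagger}w$, so that $\beta(u')=-\beta^\dagger$.
\end{proof}

Let $\tau$ range over a linear complement in $\mb{R}^N$ of the directions of $A$-conjugation, and put $u_1:=u(\tau)$. Each orbit of positive triples contains exactly one triple $(F^+,F^-,u_1F^-)$, and its stabilizer is trivial. So it suffices to choose frames for these triples. The families $u_1$, $u_3:=u_1'$, and $u_2:=u_3'$ are good and have affine $\beta$, by \eqref{eq:bruhat} and Claim \ref{cl:twist}.

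If $g$ is a frame of $(F_1,F_2,F_3)$ and $F_3=guF^-$, then $guw$ is a frame of $(F_3,F_1,F_2)$ and $F_2=guwu'F^-$. We can therefore take
\[
g_1=1,\qquad g_3=u_1w,\qquad g_2=g_3u_3w.
\]
The element $g_2u_2w$ is again a frame of $(F_1,F_2,F_3)$, so it equals $e^H$ for some $H\in\fa$. We obtain
\[
m_{13}=u_1,\qquad m_{32}=u_3,\qquad m_{21}=u_2e^{H^\dagger}.
\]
The relation $u_1wu_3wu_2w=e^H$ can be written $u_3=u_1^\dagger e^{-H^\dagger}wu_2^\dagger$. Thus $H^\dagger=-\beta(u_3)$ is affine. The other three corner matrices are the images of these under $\dagger$, and Claim \ref{cl:good} applies to them.
\end{proof}

From now on we fix a positive chart.

\subsection{Limit maps and currents}
Fix an auxiliary hyperbolic metric on $\Sigma$. A \emph{geodesic current} is a $\Gamma$-invariant Radon measure on the space of oriented geodesics of $\mb{H}^2$, or equivalently a finite flow invariant measure on $T^1\Sigma$. Unoriented currents, and in particular measured laminations, are the flip invariant ones. Multiples of the currents $\delta_\gamma$ of primitive closed geodesics are dense \cite{Sig72}.

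Every Hitchin representation $\rho$ has the following properties \cite{Lab06,FG06,GW12}:
\begin{enumerate}[(H1)]
\item There is a H\"older equivariant map $\xi:\partial\Gamma\to\mc{F}$. For $\gamma\ne1$, the element $\rho(\gamma)$ is loxodromic with attracting flag $\xi(\gamma^+)$.
\item For distinct $p,q\in\partial\Gamma$ there is $g\in G$ with $(\xi(p),\xi(q))=g(F^+,F^-)$ such that $\xi$ sends one arc of $\partial\Gamma-\{p,q\}$ into $g\mc{F}_{>0}$ and the other into $g\epsilon\mc{F}_{>0}=gw\mc{F}_{>0}$.
\item Each $\alpha_i(L_\gamma(\rho))$ is at least a positive constant times the hyperbolic length of $\gamma$.
\end{enumerate}
By \cite[Theorem 6.1 and Proposition 6.2]{BCLS15}, the map $\xi$ depends analytically on $\rho$ in a H\"older topology, and there is a H\"older function $f_\rho:T^1\Sigma\to\fa$ with periods $L_\gamma(\rho)$ that can locally be chosen analytic in $\rho$. We set $L_\mu(\rho):=\int f_\rho\,d\mu$. This is analytic in $\rho$, and linear and continuous in $\mu$. By (H3), it lies in the open positive Weyl chamber when $\mu\neq0$.

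\section{Shear coordinates for split groups}\label{sec:shear}

Throughout this section $\lambda$ is a maximal lamination. We define $\Phi$, express the holonomy as an infinite product, and prove Theorem \ref{thm:coordinates}.

\subsection{Gaps and infinite products}
Let $k$ be a compact geodesic arc with endpoints in plaques. The leaf through a point of $k\cap\lambda$ is a Lipschitz function of the point. The set $k\cap\lambda$ has zero length, and the lengths of its \emph{gaps} $k\cap R$, listed in decreasing order, decay exponentially (see \cite[\S1]{Bo96} and \cite[\S5.1]{BD17}). In particular $\sum_R|k\cap R|^\kappa<\infty$ for every $\kappa>0$.

\begin{lem}\label{lem:gaps}
A H\"older map on $k\cap\lambda$ that takes equal values at the two ends of every interior gap is constant.
\end{lem}

\begin{proof}
Removing the $n$ largest gaps leaves at most $n+1$ intervals, of total length $O(e^{-cn})$. If $\kappa$ is the H\"older exponent, any two values of the map are at distance $O(ne^{-c\kappa n})$. Let $n\to\infty$.
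\end{proof}

A family $(z_R)$ in $G$, indexed by a countable totally ordered set, is \emph{summable} if $\sum\|z_R-1\|<\infty$. The norm is taken in any faithful module. The products $\rprod z_R$ and $\lprod z_R$, in increasing and decreasing order, then converge as limits over finite subsets. All subproducts stay in a compact subset of $G$.

\begin{lem}\label{lem:reverse}
Let $(z_R)$ be summable and $Z_R:=\rprod_{R'<R}z_{R'}$. Then $(Z_Rz_RZ_R^{-1})$ is summable and $\rprod z_R=\lprod Z_Rz_RZ_R^{-1}$.
\end{lem}

\begin{proof}
For finite families the right hand side telescopes. In general, exhaust the index set by finite subsets and use dominated convergence.
\end{proof}

\subsection{The shear}
Label the vertices of every plaque counterclockwise, in a $\Gamma$-equivariant way. A \emph{side} $a$ is a plaque $P$ together with one of its boundary leaves. We think of crossing it into $P$, so it has a left and a right endpoint.

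Let $\rho$ be a Hitchin representation. Define $\tau(P)$ as the coordinate of the triple of flags at the vertices of $P$. If the left and right endpoints of $a$ have labels $j$ and $j+1$, let $g_a$ be the frame $g_j$ of this triple. Then $g_{\gamma a}=\rho(\gamma)g_a$.

For distinct plaques $P,Q$, let $(P,Q)$ be the set of plaques separating them, ordered from $P$ to $Q$. Going from $P$ to $Q$, we enter $R\in(P,Q)$ through a side $a$ and leave it through a side $b$. Put $\gin{R}:=g_a$ and $\gout{R}:=g_bw$, and define $\gout{P}$ and $\gin{Q}$ in the same way. Then
\[
m_R:=(\gin{R})^{-1}\gout{R}=u_Re^{h_R}
\]
is a corner matrix evaluated at $\tau(R)$. We call $R$ a \emph{left turn} if $b$ contains the left endpoint of $a$, so that $u_R\in U^+_{>0}$. Otherwise $R$ is a \emph{right turn} and $u_R\in U^-_{>0}$.

The element $n_R:=\gin{R}u_R(\gin{R})^{-1}$ carries the pair of flags of $a$ to that of $b$. It is the only such element in the unipotent radical of the stabilizer of their common flag. Let $k$ be a geodesic arc from $P$ to $Q$. As $\xi$ is H\"older, $\|n_R-1\|=O(|k\cap R|^\kappa)$ for some $\kappa>0$. So we can form the \emph{slithering map} of Bonahon and Dreyer,
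\[
S(P,Q):=\lprod_{R\in(P,Q)}n_R.
\]

\begin{lem}\label{lem:shear}
There is a unique $\sigma(P,Q)\in\fa$ with $\gin{Q}=S(P,Q)\gout{P}e^{\sigma(P,Q)}$. The pair $(\tau,\sigma)$ is $\Gamma$-invariant, and for $R\in(P,Q)$ we have
\begin{equation}\label{eq:cocycle}
\sigma(Q,P)=\sigma(P,Q)^\dagger,\qquad\sigma(P,Q)=\sigma(P,R)+h_R+\sigma(R,Q).
\end{equation}
\end{lem}

\begin{proof}
Let $l$ be a leaf crossing $k$, with left and right endpoints $p,q$. Let $D(l)\in G/A$ be the coset of frames of $(\xi(p),\xi(q),\xi(z))$, for $z$ on the side of $Q$. By (H2) it does not depend on $z$, and it equals $\gin{R}A$ and $\gout{R}A$ on the entry and exit sides of a plaque $R$. The map $D$ is H\"older.

Let $S(l)$ be the product of the $n_R$ over the plaques that precede $l$. This is H\"older too, because the sum of $|k\cap R|^\kappa$ over the gaps in an interval of length $d$ is $O(d^{\kappa/2})$. Across the gap of $R$, both $S(l)$ and $D(l)$ are multiplied on the left by $n_R$. By Lemma \ref{lem:gaps}, $S(l)^{-1}D(l)$ is constant. This is the first assertion.

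Invariance is clear. The identities \eqref{eq:cocycle} follow from $S(Q,P)=S(P,Q)^{-1}$, from $S(P,Q)=S(R,Q)n_RS(P,R)$, and from $n_R\gin{R}=\gout{R}e^{-h_R}$.
\end{proof}

\subsection{The product formula}
Consider the affine space of all $\Gamma$-invariant pairs $x=(\tau,\sigma)$ that satisfy \eqref{eq:cocycle}. Here $u_R$ and $h_R$ are computed from $\tau(R)$ using the chart. For $R\in(P,Q)$ set
\[
z_R:=e^{\sigma(P,R)}u_Re^{-\sigma(P,R)}.
\]

\begin{dfn}[Summable Coordinates]
Let $\mc{C}_\lambda$ be the set of those $x$ for which $(z_R)_{R\in(P,Q)}$ is summable for all $P\neq Q$. For $x\in\mc{C}_\lambda$ define
\begin{equation}\label{eq:M}
M(P,Q):=\Big(\rprod_{R\in(P,Q)}z_R\Big)e^{\sigma(P,Q)}.
\end{equation}
\end{dfn}

In a positive module, the entries of $z_R-1$ are exponential sums in $x$, so their sum is a convex function. Hence $\mc{C}_\lambda$ is convex, and \eqref{eq:M} converges uniformly on every simplex in $\mc{C}_\lambda$. Expanding the product, we see that \emph{the entries of $M(P,Q)$ are exponential sums on $\mc{C}_\lambda$}. In particular they are analytic in the interior of every simplex.

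Substituting \eqref{eq:cocycle} and $m_{kj}=m_{jk}^\dagger$ in \eqref{eq:M} gives, for $R\in(P,Q)$,
\begin{equation}\label{eq:mult}
M(Q,P)=M(P,Q)^\dagger,\qquad M(P,Q)=M(P,R)\,m_R\,M(R,Q).
\end{equation}

\begin{pro}\label{pro:product}
For every Hitchin representation $\rho$, the pair $\Phi(\rho)=(\tau,\sigma)$ belongs to $\mc{C}_\lambda$, and $(\gout{P})^{-1}\gin{Q}=M(P,Q)$.
\end{pro}

\begin{proof}
By the definition of $\sigma(P,R)$, we have
\[
S(P,R)^{-1}n_RS(P,R)=\gout{P}z_R(\gout{P})^{-1}.
\]
Apply Lemma \ref{lem:reverse} to the family $n_R^{-1}$ and take inverses. It follows that $(z_R)$ is summable and that $S(P,Q)\gout{P}=\gout{P}\rprod z_R$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:coordinates}}
\begin{proof}[Proof of Theorem \ref{thm:coordinates}]
We construct the inverse of $\Phi$ on $\mc{C}_\lambda$.

\emph{Step 1: A representation.} Let $x\in\mc{C}_\lambda$. For sides $a,b$ of the same plaque $P$, with labels $j,k$, put $K(a,b):=g_j^{-1}g_k$, evaluated at $\tau(P)$. For sides $a,b$ of distinct plaques $P,Q$, put
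\[
K(a,b):=K(a,a')\,wM(P,Q)\,K(b',b),
\]
where $a',b'$ are the sides of $P,Q$ that face each other. By \eqref{eq:mult}, we have $K(b,a)=K(a,b)^{-1}$. We also have $K(a,b)K(b,c)=K(a,c)$ whenever the plaque of $b$ equals or separates those of $a$ and $c$. As $\lambda$ is maximal, for any three plaques there is a plaque that equals one of, or separates, each two of them. So the identity holds for all $a,b,c$.

Fix a side $a_0$, and define $g_a:=K(a_0,a)$ and $\rho_x(\gamma):=K(a_0,\gamma a_0)$. By invariance, $\rho_x$ is a representation and $g_{\gamma a}=\rho_x(\gamma)g_a$. If $x=\Phi(\rho)$, then $\rho_x$ is conjugate to $\rho$ by Proposition \ref{pro:product}. Since $\rho_x$ is continuous along segments of the convex set $\mc{C}_\lambda$, it is a Hitchin representation for every $x$. Let $\xi$ be its limit map.

If the axis of $\gamma$ enters a plaque $R$ through the side $a$, then
\begin{equation}\label{eq:holonomy}
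g_a^{-1}\rho_x(\gamma)g_a=m_RM(R,\gamma R).
\end{equation}

\emph{Step 2: Its limit map.} Take a positive module with $\omega_V$ regular, so that $gF^+\mapsto[gv^+]$ embeds $\mc{F}$ in $\mb{P}(V)$. Let $\mc{P}$ be the closed set of flags represented by non-negative vectors. The matrix \eqref{eq:holonomy} is non-negative, and so is its image under $\dagger$. By the Perron--Frobenius theorem,
\[
\xi(\gamma^+)\in g_a\mc{P},\qquad\xi(\gamma^-)\in g_aw\mc{P}.
\]
Axes are dense in the space of geodesics. Hence $\xi$ sends the closed arc of $\partial\Gamma$ in front of $a$ into $g_a\mc{P}$, and the closed arc behind $a$ into $g_aw\mc{P}=g_a\epsilon\mc{P}$.

Let $p$ be the left endpoint of $a$, and let $b$ be the other side of $R$ ending at $p$. Then $g_bw=g_aue^h$ with $u\in U^+_{>0}$. As $p$ lies in the closed arcs behind both $a$ and $b$, we get
\[
g_a^{-1}\xi(p)\in\epsilon\mc{P}\cap u\mc{P}.
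\]
Represent this flag by $uy$ with $y\ge0$. Entrywise, $u\ge1+tE_i^+$ for some $t>0$. If $E_i^+y\neq0$, then $uy$ has two positive coordinates on which $\epsilon$ acts with opposite signs. This is impossible for a point of $\epsilon\mc{P}$. So $y$ is fixed by $U^+$, and $\xi(p)=g_aF^+$.

\emph{Step 3: Its coordinates.} By Step 2, the flags of $\rho_x$ at the vertices of each plaque $P$ form a triple with coordinate $\tau(P)$, and the $g_a$ are its frames. With $Z_R$ as in Lemma \ref{lem:reverse}, we have $\gin{R}=\gout{P}Z_Re^{\sigma(P,R)}$, and therefore
\[
n_R=\gout{P}Z_Rz_RZ_R^{-1}(\gout{P})^{-1}.
\]
That lemma gives $S(P,Q)\gout{P}=\gout{P}\rprod z_R=\gin{Q}e^{-\sigma(P,Q)}$. Thus $\Phi(\rho_x)=x$, and $\Phi:\Hit\to\mc{C}_\lambda$ is a bijection.

\emph{Step 4: Regularity.} The inverse of $\Phi$ is injective and analytic in the interior of every simplex. So the affine hull of $\mc{C}_\lambda$ has dimension at most $\dim\Hit$. Since $\xi$ is analytic in $\rho$ in a H\"older topology, the $n_R$ extend holomorphically near any $\rho$ with a uniform bound $\|n_R-1\|=O(|k\cap R|^\kappa)$. Hence $\Phi$ is analytic. By invariance of domain, the affine hull has dimension $\dim\Hit$ and $\mc{C}_\lambda$ is open in it.
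\end{proof}

\section{Length functions on Hitchin components}\label{sec:length}

In this section we prove Theorems \ref{thm:convex} and \ref{thm:domination}. Until the proof of Theorem \ref{thm:convex}, we fix a positive module $V$ and a segment $x+tv$ in $\mc{C}_\lambda$, where $v=(\dot\tau,\dot\sigma)$ and $t$ ranges over an open interval $I$. We also fix a compact interval $J\subset I$.

\subsection{Convex matrices}
Let $f=\sum c_ke^{p_kt}$ be a non-zero exponential sum on $I$. Then $(\log f)''(t)$ is the variance of the numbers $p_k$ for the probability weights $c_ke^{p_kt}/f(t)$. So $(\log f)''>0$ everywhere, unless $f$ is a single exponential.

\begin{dfn}[Convex Matrix]
A matrix of exponential sums is \emph{$c$-convex} if $\log f-ct^2/2$ is convex on $J$ for each non-zero entry $f$.
\end{dfn}

All the matrices $m_R$ and $M(P,Q)$ are $0$-convex. Sums of log-convex functions are log-convex. Hence the product of a $c$-convex and a $c'$-convex matrix is $(c+c')$-convex. Applying this to powers and using Gelfand's formula, as in \cite{Kin61}, we obtain:

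\begin{lem}\label{lem:kingman}
If an invertible matrix is $c$-convex and has spectral radius $\varrho(t)$, then $\log\varrho(t)-ct^2/2$ is convex on $J$.
\end{lem}

\subsection{Rigidity of blocks}
\begin{lem}\label{lem:rigid}
Let $P_0,P,Q,Q_0$ be distinct plaques met in this order by a geodesic. Suppose that each of $(P_0,P)$ and $(Q,Q_0)$ contains both a left and a right turn. If one of $\dot\tau(P),\dot\tau(Q),\dot\sigma(P,Q)$ is non-zero, then $M(P_0,Q_0)$ is $c$-convex for some $c>0$.
\end{lem}

\begin{proof}
Write $M(P_0,Q_0)=\Pi_1\Pi_2\Pi_3e^{\sigma(P_0,Q_0)}$, where $\Pi_1,\Pi_2,\Pi_3$ are the products of the $z_R$ over $R<P$, over $P\le R\le Q$, and over $R>Q$. By \eqref{eq:strict}, all entries of $\Pi_1$ and $\Pi_3$ are positive.

Suppose that the conclusion fails. As $J$ is compact, some entry $(b_0,b_1)$ of $\Pi_1\Pi_2\Pi_3$ is then a single exponential, a multiple of $e^{st}$. Every subsum of this entry is also a multiple of $e^{st}$.

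Keeping only the term $1$ in the expansion of $\Pi_2$ gives the subsum $(\Pi_1)_{b_0b}(\Pi_3)_{bb_1}$ for each basis vector $b$. Thus there are numbers $p_b$ such that $(\Pi_1)_{b_0b}$ and $(\Pi_3)_{bb_1}$ are positive multiples of $e^{p_bt}$ and $e^{(s-p_b)t}$. For $P\le R\le Q$, the product $(\Pi_1)_{b_0b}(z_R)_{bb'}(\Pi_3)_{b'b_1}$ is a subsum too. So $(z_R)_{bb'}$ is a multiple of $e^{(p_{b'}-p_b)t}$. With $\Delta:={\rm diag}(p_b)$, this says
\[
z_R^{-1}\dot z_R=\Delta-z_R^{-1}\Delta z_R\qquad(P\le R\le Q).
\]

The trace form of ${\rm End}(V)$ is non-degenerate on the Lie algebra $\mathfrak{g}$ of $G$. So there is a $G$-equivariant projection ${\rm End}(V)\to\mathfrak{g}$. The image $H$ of $\Delta$ commutes with $A$, and hence lies in $\fa$. Projecting the identity above gives $z_R^{-1}\dot z_R=H-\Ad(z_R^{-1})H$. In other words, $e^{tH}z_R(t)e^{-tH}$ is constant.

In particular the $A$-conjugacy class of $u_R$ is constant. This class determines the orbit of the triple of flags of $R$, which is $(F^+,F^-,u_RF^\mp)$ for $u_R\in U^\pm_{>0}$. Therefore $\dot\tau(R)=0$, and $u_R,h_R$ are constant. Since $A$ acts freely on $U^\pm_{>0}$, we get $\dot\sigma(P_0,R)=-H$ for all $P\le R\le Q$. By \eqref{eq:cocycle},
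\[
\dot\sigma(P,Q)=\dot\sigma(P_0,Q)-\dot\sigma(P_0,P)=0.
\]
This contradicts the hypothesis.
\end{proof}

\subsection{Strictly convex directions}
\begin{pro}\label{pro:lower}
For every current $\mu$, the function $t\mapsto L_\mu^{\omega_V}(x+tv)$ is convex. If $v\notin\mc{N}_\mu$, its second derivative is positive.
\end{pro}

\begin{proof}
A closed geodesic that is not a leaf enters a plaque. For it, convexity follows from \eqref{eq:holonomy} and Lemma \ref{lem:kingman}. There are only finitely many closed leaves, so we can write $\mu=\lim s_n\delta_{\gamma_n}$ with $\gamma_n$ primitive and not a leaf. Convexity passes to the limit.

Assume that $v\notin\mc{N}_\mu$. There are plaques $P,Q$, met in this order by a geodesic in the support of $\mu$, such that one of $\dot\tau(P),\dot\tau(Q),\dot\sigma(P,Q)$ is non-zero. Meeting $P$ and then $Q$ is an open condition. By Poincar\'e recurrence, it is satisfied by a geodesic $\eta$ in the support whose projection to $T^1\Sigma$ is recurrent in both directions.

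\begin{claim}\label{cl:turns}
Every forward or backward ray of $\eta$ meets both left and right turns.
\end{claim}

\begin{proof}[Proof of the claim]
The geodesic $\eta$ crosses a leaf. By recurrence, it crosses leaves at arbitrarily large times with angle bounded away from zero. The endpoints of these leaves are distinct from $\eta(+\infty)$ and converge to it. If a forward ray met only left turns, then by Lemma \ref{lem:gaps} all the leaves it crosses would have the same left endpoint, a contradiction. The other cases are symmetric.
\end{proof}

We can thus choose $P_0,Q_0$ along $\eta$ as in Lemma \ref{lem:rigid}, and $M(P_0,Q_0)$ is $c$-convex with $c>0$. Take small open discs $B\subset P_0$ and $B'\subset Q_0$ centered on $\eta$. Let $O$ be the open set of geodesics meeting $B$ and then $B'$. As $\eta\in O$, we have $\mu(O)>0$. Let $\Lambda$ be a compact convex set containing $B\cup B'$, and let $n_1$ be the number of $\beta\in\Gamma$ with $\beta\Lambda\cap\Lambda\neq\emptyset$.

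\begin{claim}\label{cl:count}
If $\gamma$ is primitive and not a leaf, then $L^{\omega_V}_\gamma-\frac{c}{2n_1}\delta_\gamma(O)t^2$ is convex on $J$.
\end{claim}

\begin{proof}[Proof of the claim]
The number $m:=\delta_\gamma(O)$ counts the cosets $\langle\gamma\rangle\beta$ such that the axis of $\gamma$ belongs to $\beta O$. For each such $\beta$, choose a segment of the axis from $\beta B$ to $\beta B'$. It lies in $\beta\Lambda$, so it meets at most $n_1$ of these segments, itself included.

Let $R$ be a plaque on the axis. Between $R$ and $\gamma^nR$ there are $nm-O(1)$ segments, and we can select at least $(nm-O(1))/n_1$ pairwise disjoint ones. By \eqref{eq:mult}, the matrix $m_RM(R,\gamma^nR)$ is a product of $0$-convex matrices in which each selected segment contributes a factor $M(\beta P_0,\beta Q_0)=M(P_0,Q_0)$. Hence it is $c(nm-O(1))/n_1$-convex. Apply Lemma \ref{lem:kingman}, divide by $n$, and let $n\to\infty$.
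\end{proof}

As $O$ is open, $\liminf s_n\delta_{\gamma_n}(O)\ge\mu(O)$. By Claim \ref{cl:count}, the second derivative of $L^{\omega_V}_\mu$ is at least $c\mu(O)/n_1$ in the interior of $J$. The interval $J$ was arbitrary.
\end{proof}

\subsection{Affine directions}
\begin{pro}\label{pro:affine}
If $v\in\mc{N}_\mu$, then $t\mapsto L_\mu(x+tv)$ is affine.
\end{pro}

\begin{proof}
Almost every ergodic component of $\mu$ is supported in the support of $\mu$. So we may assume that $\mu$ is an ergodic probability measure. Let $\eta$ be a recurrent geodesic in its support that is generic for $\mu$. Choose $t_n\to\infty$ and $\gamma_n\in\Gamma$ with $\gamma_n^{-1}\dot\eta(t_n)\to\dot\eta(0)$. The axis of $\gamma_n$ shadows $\eta([0,t_n])$ with an error tending to zero. Therefore $\gamma_n^\pm\to\eta(\pm\infty)$, and
\[
L_\mu=\lim L_{\gamma_n}/t_n\quad\text{on }\mc{C}_\lambda.
\]

\emph{Case 1: $\eta$ is not a leaf.} We may assume that at time $0$ it enters a plaque $R$ through a side $a$. For large $n$, it enters $\gamma_nR$ through $\gamma_na$. So $\rho(\gamma_n)$ is conjugate to $K(a,\gamma_na)=m_RM(R,\gamma_nR)$. This matrix involves only the triangle invariants and shears of plaques met by $\eta$. It is therefore constant in the direction $v$, and so is $L_\mu$.

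\emph{Case 2: $\eta$ is a leaf.} We show that $L_\mu$ is affine on all of $\mc{C}_\lambda$. Let $P,Q$ be plaques containing the endpoints of an arc that crosses $\eta$ at $\eta(0)$. For large $n$, the leaf $\gamma_n^{-1}\eta$ also separates $P$ from $Q$, with $P$ on the same side. Thus $(P,\gamma_nQ)$ is an initial part of $(P,Q)$ followed by a final part of $\gamma_n(P,Q)$. By \eqref{eq:cocycle} and \eqref{eq:M},
\[
(\gout{P})^{-1}\rho(\gamma_n)\gin{Q}=M(P,\gamma_nQ)=B_n\,e^{\sigma(P,\gamma_nQ)}\,e^{-\sigma(P,Q)}B_n'e^{\sigma(P,Q)},
\]
where $B_n,B_n'$ are subproducts of $\rprod_{(P,Q)}z_R$. For a fixed $\rho$ they stay in a compact set.

Denote by $H^+$ the point of the closed positive chamber in the Weyl orbit of $H\in\fa$. The formula shows that the Cartan projection of $\rho(\gamma_n)$ is at bounded distance from $\sigma(P,\gamma_nQ)^+$. It is also at bounded distance from the Jordan projection. Indeed, the flags $\xi(\gamma_n^\pm)$ converge to a transverse pair, so a bounded sequence conjugates $\rho(\gamma_n)$ into $T$. We conclude that
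\[
L_\mu=\lim\big(\sigma(P,\gamma_nQ)/t_n\big)^+.
\]
The affine maps $\sigma(P,\gamma_nQ)/t_n$ are pointwise bounded on $\mc{C}_\lambda$, so a subsequence converges to an affine map $s$, and $L_\mu=s^+$. Since $L_\mu$ takes regular values and $\mc{C}_\lambda$ is connected, $s$ takes values in a single open chamber. Hence $s^+$ is affine.
\end{proof}

\subsection{The proof of Theorem \ref{thm:convex}}
\begin{proof}[Proof of Theorem \ref{thm:convex}]
\emph{Parts (a) and (b).} A non-zero dominant $\varphi$ is a positive combination of weights $\omega_V$. Apply Propositions \ref{pro:lower} and \ref{pro:affine}.

\emph{Part (c).} By (b), we must show that $\mc{N}_\mu=0$ exactly when all leaves are crossed.

Suppose that they are, and let $v\in\mc{N}_\mu$. A geodesic crossing a side of a plaque meets that plaque and another one. So $\dot\tau=0$, and $\dot\sigma$ is additive by \eqref{eq:cocycle}. Let $k$ be an arc from $P$ to $Q$. Consider the function on $k-\lambda$ that equals $0$ on $P$ and $\dot\sigma(P,R)$ on any other plaque $R$. Given $p\in k\cap\lambda$, some geodesic in the support crosses the leaf through $p$. It then crosses all the leaves meeting a small interval of $k$ around $p$, and so it meets all the plaques that meet this interval. By additivity, our function is constant there. It thus extends to a locally constant function on $k$, and $\dot\sigma(P,Q)=0$.

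Conversely, suppose that some leaves are not crossed. They form a sublamination, which carries a transverse measure $\nu\neq0$. Choose $H\neq0$ in $\fa$ with $H^\dagger=H$. Define $v$ by $\dot\tau=0$ and $\dot\sigma(P,Q)=\nu(P,Q)H$, where $\nu(P,Q)$ is the mass of the leaves separating $P$ from $Q$. Adding $tv$ preserves \eqref{eq:cocycle}. It also preserves summability, as $\nu(P,R)\le\nu(P,Q)$ for $R\in(P,Q)$. So $v$ is a non-zero element of $\mc{N}_\mu$.

\emph{Necessity of dominance.} Co-orient a non-separating closed leaf, and let $\gamma$ be a simple closed geodesic crossing it once, positively. For $H\in\fa$ put $\sigma_H(P,Q):=n_+H+n_-H^\dagger$, where $n_\pm$ count the lifts of the leaf crossed positively and negatively from $P$ to $Q$. As above, $x+\sigma_H\in\mc{C}_\lambda$ for all $H$.

By \eqref{eq:holonomy}, the holonomy of $\gamma$ at this point is conjugate to $e^HB$. Here $B$ is independent of $H$, and is non-negative with positive diagonal in every positive module. The spectral radius of $e^HB$ lies between its largest diagonal entry and its norm. Hence $L_\gamma(x+\sigma_H)=H^++O(1)$. If $L_\gamma^\psi$ is convex, rescaling shows that $H\mapsto\psi(H^+)$ is convex.

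Take $H$ in the open positive chamber. The midpoint of $H$ and its reflection in $\ker\alpha_i$ is $H-\frac12\alpha_i(H)\alpha_i^\vee$, which lies in the closed positive chamber. Convexity gives $\psi(H)-\frac12\alpha_i(H)\psi(\alpha_i^\vee)\le\psi(H)$, that is, $\psi(\alpha_i^\vee)\ge0$.
\end{proof}

\subsection{Uniform domination}
\begin{proof}[Proof of Theorem \ref{thm:domination}]
Choose distinct laminations $\lambda_1,\lambda_2$ that are both minimal and maximal. (The support of almost every measured lamination has these properties.) They share no leaf, so any geodesic crosses one of them. The leaves not crossed by a given current form a sublamination. By minimality, every current $\mu\neq0$ crosses all the leaves of $\lambda_1$ or all the leaves of $\lambda_2$.

Let $\rho_k$ be the midpoint of $\rho$ and $\vartheta\rho$ in $\mc{C}_{\lambda_k}$, for $k=1,2$. Let $\rho_3$ be the midpoint of $\rho_1$ and $\rho_2$ in $\mc{C}_{\lambda_1}$. If $\varphi\neq0$ is dominant and $\vartheta$-invariant, then $L^\varphi_\mu(\vartheta\rho)=L^\varphi_\mu(\rho)$. By Theorem \ref{thm:convex}, we have $L^\varphi_\mu(\rho_k)\le L^\varphi_\mu(\rho)$ for $k=1,2$, and at least one of these inequalities is strict. Hence
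\[
L^\varphi_\mu(\rho_3)<L^\varphi_\mu(\rho)
\]
for all such $\varphi$ and all $\mu\neq0$. Up to scaling, the pairs $(\varphi,\mu)$ form a compact space. So the ratio of the two sides is at most some $c<1$.

We conclude with the fixed point argument of Gupta \cite{Gup26}. Let $\mc{D}$ be the set of $j\in\Hit$ with $L^\varphi_\gamma(j)\le cL^\varphi_\gamma(\rho)$ for all $\gamma$ and all $\vartheta$-invariant dominant $\varphi$. It contains $\rho_3$, and is closed, $\vartheta$-invariant, and convex in $\mc{C}_{\lambda_1}$. It is compact, because a subset of the character variety on which the Jordan projection of each element is bounded is relatively compact \cite{Par12}. By Brouwer's theorem, $\vartheta$ fixes some $j\in\mc{D}$.

Finally, the translation length of $j(\gamma)$ in the symmetric space is the Killing norm of $L_\gamma(j)$. The functional $\langle L_\gamma(j),\bullet\rangle$ is dominant and $\vartheta$-invariant. Thus $|L_\gamma(j)|^2\le c\langle L_\gamma(j),L_\gamma(\rho)\rangle$, and $|L_\gamma(j)|\le c|L_\gamma(\rho)|$.
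\end{proof}

\section{Length functions in anti de Sitter 3-manifolds}\label{sec:ads}

We now take $G=\PGL_2(\mb{R})$ and prove Theorems \ref{thm:ads} and \ref{thm:earthquakes}. Let $Z_t$ be the earthquake path of a measured lamination $\nu$ through $Z_0=Z$. Write $\ell(t):=\ell_{Z_t}(\gamma)$ and $i:=i(\nu,\gamma)$.

Mess \cite{M07} proves that $(Z,\nu)$ are the data of a boundary component of the convex core of the manifold with parameters $X,Y$ exactly when $\{X,Y\}=\{Z_{-1},Z_1\}$. If $\lambda$ is a maximal lamination containing the support of $\nu$, then the shear cocycle of $Z_t$ is $\sigma+t\nu$ \cite{Bo96}.

\subsection{The global inequality}
\begin{pro}\label{pro:ads}
The inequality of Theorem \ref{thm:ads} holds for every $\kappa\ge1/2$.
\end{pro}

\begin{proof}
If $i=0$, then $\ell(t)$ is constant and equality holds. Otherwise the axis of $\gamma$ enters a plaque. Lift the factors of \eqref{eq:holonomy} to non-negative matrices in ${\rm SL}_2(\mb{R})$. We obtain a matrix
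\[
\Pi(t)\begin{pmatrix}e^{s+bt}&0\\0&e^{-s-bt}\end{pmatrix},\qquad b=i/2,
\]
where $s\in\mb{R}$ and the entries of $\Pi(t)-1$ are exponential sums. Taking traces,
\begin{equation}\label{eq:trace}
\cosh(\ell(t)/2)=\cosh(s+bt)+f(t)
\end{equation}
for an exponential sum $f$. In particular $f(1)f(-1)\ge f(0)^2$. Adding $1$ to both sides gives
\[
2\cosh^2\frac{\ell(\pm1)}{4}=2\cosh^2\frac{s\pm b}{2}+f(\pm1).
\]
By the Cauchy--Schwarz inequality,
\begin{align*}
2\cosh\frac{\ell(1)}{4}\cosh\frac{\ell(-1)}{4}&\ge2\cosh\frac{s+b}{2}\cosh\frac{s-b}{2}+\sqrt{f(1)f(-1)}\\
&\ge\cosh s+\cosh b+f(0)\\
&=\cosh\frac{\ell(0)}{2}+\cosh\frac{i}{2}.
\end{align*}
The left hand side is $\cosh(\ell_{X,Y}(\gamma)/2)+\cosh(\theta_{X,Y}(\gamma)/2)$. This proves the case $\kappa=1/2$.

By convexity, $\ell(0)\le\ell_{X,Y}(\gamma)$. By \eqref{eq:trace}, $i\le|s+b|+|s-b|\le\ell_{X,Y}(\gamma)$. So the inequality for $\kappa=1/2$ has the form $y_1+y_2\le y_3+y_4$ with $y_1,y_2\le y_3$. Such an inequality persists after applying an increasing convex function to each term. For $\kappa\ge1/2$, the function $y\mapsto\cosh(2\kappa\,{\rm arccosh}\,y)$ is increasing and convex on $[1,\infty)$.
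\end{proof}

\subsection{The optimal second variation}
Suppose that the inequality of Theorem \ref{thm:ads} holds for some $\kappa>0$. Apply it to $Z_{-t},Z_t$, whose bending lamination is $t\nu$. The terms of order $t^2$ give
\begin{equation}\label{eq:taylor}
\ddot\ell\ge\frac{\kappa}{\sinh(\kappa\ell)}\,(i^2-\dot\ell^2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:earthquakes}]
The bound is \eqref{eq:taylor} for $\kappa=1/2$. We show that it is optimal.

Embed in $\Sigma$, with essential boundary, the torus $\mb{R}^2/(2\mb{Z})^2$ with one hole in each of the squares $[0,1]^2$ and $[1,2]^2$. Let $\gamma,\gamma'$ be the horizontal curves at heights $0,1$, and let $\zeta_1,\zeta_2$ be the vertical curves at abscissas $0,1$. The curves $\zeta_1,\zeta_2$ cut $\gamma$ into two arcs. Each arc is a side of a square without hole whose opposite side is on $\gamma'$. These two squares lie on different sides of $\gamma$.

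Consider a hyperbolic structure in which $\gamma$ has the prescribed length $\ell$. In the upper half-plane, let the axis of $\gamma$ be the imaginary axis. Write the endpoints of consecutive lifts $\tilde\zeta_1,\tilde\zeta_2$ crossing it as $-e^{p_j-y_j}$ and $e^{p_j+y_j}$, where $d:=p_2-p_1\in(0,\ell)$. The lift $\tilde\zeta_j$ crosses the axis at height $e^{p_j}$, at an angle with cosine $\tanh y_j$ and sine $1/\cosh y_j$.

Let $\nu:=m\cosh(y_1)\zeta_1+m\cosh(y_2)\zeta_2$ with $m>0$. The formulas of Kerckhoff \cite{K83} and Wolpert \cite{Wol83} (see also \cite{Gen15}) give, for the appropriate direction of the earthquake,
\begin{gather*}
i=m(\cosh y_1+\cosh y_2),\qquad\dot\ell=m(\sinh y_1+\sinh y_2),\\
2\sinh(\ell/2)\,\ddot\ell=2m^2\big(\cosh(\ell/2)+\cosh(\ell/2-d)\big).
\end{gather*}
Hence
\begin{equation}\label{eq:ratio}
\frac{\dot\ell}{i}=\tanh\frac{y_1+y_2}{2},\qquad\frac{2\sinh(\ell/2)\,\ddot\ell}{i^2-\dot\ell^2}=\frac{\cosh(\ell/2)+\cosh(\ell/2-d)}{1+\cosh(y_1-y_2)}.
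\end{equation}

Twisting along $\gamma$ preserves the lengths of $\gamma$ and $\gamma'$. As the twist runs over $\mb{R}$, both angles run from one end of $(0,\pi)$ to the other, so $y_1+y_2$ takes every real value. Choosing the twist and then $m$, we can therefore realize the prescribed $\ell,\dot\ell,i$ with $\gamma'$ as short as we like.

Now let the length of $\gamma'$ tend to zero. Up to relabeling, $\tilde\zeta_1$ and $\tilde\zeta_2$ cross a common lift of $\gamma'$ to the right of the axis, while $\tilde\zeta_2$ and $\gamma\tilde\zeta_1$ cross a common lift to its left. By the collar lemma, the distance from these lifts to the axis tends to infinity. So the ratio of the two endpoints of each of them tends to $1$. It follows that
\[
(p_2+y_2)-(p_1+y_1)\to0,\qquad(p_1+\ell-y_1)-(p_2-y_2)\to0.
\]
Thus $d\to\ell/2$ and $y_1-y_2\to\ell/2$, and the second ratio in \eqref{eq:ratio} tends to $1$.
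\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ads}]
Proposition \ref{pro:ads} covers $\kappa\ge1/2$. The function $\kappa\mapsto\kappa/\sinh(\kappa\ell)$ is strictly decreasing. So for $\kappa<1/2$, inequality \eqref{eq:taylor} would contradict the optimality in Theorem \ref{thm:earthquakes}.
\end{proof}

\begin{thebibliography}{MMMZ23}

\bibitem[BG26]{BG26}
P. Barman and S. Gupta, \emph{Entropy and domination for quasi-Hitchin representations}, arXiv:2608.27939.

\bibitem[BBFS13]{BBFS13}
M. Bestvina, K. Bromberg, K. Fujiwara, and J. Souto, \emph{Shearing coordinates and convexity of length functions on Teichm\"uller space}, Amer. J. Math. \textbf{135} (2013), 1449--1476.

\bibitem[Bo96]{Bo96}
F. Bonahon, \emph{Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form}, Ann. Fac. Sci. Toulouse \textbf{5} (1996), 233--297.

\bibitem[BD17]{BD17}
F. Bonahon and G. Dreyer, \emph{Hitchin characters and geodesic laminations}, Acta Math. \textbf{218} (2017), 201--295.

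\bibitem[BCLS15]{BCLS15}
M. Bridgeman, R. Canary, F. Labourie, and A. Sambarino, \emph{The pressure metric for Anosov representations}, Geom. Funct. Anal. \textbf{25} (2015), 1089--1179.

\bibitem[BL23]{BL23}
M. Bridgeman and F. Labourie, \emph{Ghost polygons, Poisson bracket and convexity}, arXiv:2307.04380.

\bibitem[FG06]{FG06}
V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES \textbf{103} (2006), 1--211.

\bibitem[Gen15]{Gen15}
M. Gendulphe, \emph{Derivatives of length functions and shearing coordinates on Teichm\"uller spaces}, arXiv:1506.06576.

\bibitem[GW12]{GW12}
O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. \textbf{190} (2012), 357--438.

\bibitem[Gup26]{Gup26}
S. Gupta, \emph{Length-convexity and domination for Hitchin representations}, arXiv:2610.24606.

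\bibitem[Hit92]{Hit92}
N. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology \textbf{31} (1992), 449--473.

\bibitem[IO20]{IO20}
T. Ishibashi and H. Oya, \emph{Wilson lines and their Laurent positivity}, arXiv:2011.14260.

\bibitem[K83]{K83}
S. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. \textbf{117} (1983), 235--265.

\bibitem[Kin61]{Kin61}
J. F. C. Kingman, \emph{A convexity property of positive matrices}, Quart. J. Math. \textbf{12} (1961), 283--284.

\bibitem[Lab06]{Lab06}
F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. \textbf{165} (2006), 51--114.

\bibitem[LZ17]{LZ17}
G.-S. Lee and T. Zhang, \emph{Collar lemma for Hitchin representations}, Geom. Topol. \textbf{21} (2017), 2243--2280.

\bibitem[Lus93]{Lus93}
G. Lusztig, \emph{Introduction to quantum groups}, Progr. Math. 110, Birkh\"auser, 1993.

\bibitem[Lus94]{Lus94}
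G. Lusztig, \emph{Total positivity in reductive groups}, Lie theory and geometry, Progr. Math. 123, Birkh\"auser, 1994, 531--568.

\bibitem[MMMZ23]{MMMZ23}
S. Maloni, G. Martone, F. Mazzoli, and T. Zhang, \emph{$d$-pleated surfaces and their shear-bend coordinates}, arXiv:2305.11780.

\bibitem[MV22]{MV22}
F. Mazzoli and G. Viaggi, \emph{Length functions in Teichm\"uller and anti de Sitter geometry}, arXiv:2212.11106.

\bibitem[M07]{M07}
G. Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata \textbf{126} (2007), 3--45.

\bibitem[Par12]{Par12}
A. Parreau, \emph{Compactification d'espaces de repr\'esentations de groupes de type fini}, Math. Z. \textbf{272} (2012), 51--86.

\bibitem[Pfe22]{Pfe22}
M. Pfeil, \emph{Cataclysms for Anosov representations}, Geom. Dedicata \textbf{216} (2022).

\bibitem[Sig72]{Sig72}
K. Sigmund, \emph{On the space of invariant measures for hyperbolic flows}, Amer. J. Math. \textbf{94} (1972), 31--37.

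\bibitem[The14]{The14}
G. Th\'eret, \emph{Convexity of length functions and Thurston's shear coordinates}, arXiv:1408.5771.

\bibitem[Tho17]{Tho17}
N. Tholozan, \emph{Volume entropy of Hilbert metrics and length spectrum of Hitchin representations into ${\rm PSL}(3,\mb{R})$}, Duke Math. J. \textbf{166} (2017), 1377--1403.

\bibitem[Wol83]{Wol83}
S. Wolpert, \emph{On the symplectic geometry of deformations of a hyperbolic surface}, Ann. of Math. \textbf{117} (1983), 207--234.

\end{thebibliography}
\end{document}
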